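\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{mydef}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\J}{\mathbf{J}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ep}{\epsilon}
\newcommand{\om}{\omega}
\newcommand{\vs}{\varsigma}
\newcommand{\cL}{\mathcal{L}}
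\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cm}{c_{\mathrm m}}
\newcommand{\cp}{c_{\mathrm p}}
\newcommand{\dBL}{d_{\mathrm{BL}}}
\newcommand{\tb}{\tilde\beta}

\begin{document}

\title[Failure of Mean-Field Convergence for $L^p$ Data]{Failure of Mean-Field Convergence for Point Vortices and Coulomb Systems with Independent $L^p$ Initial Data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study first-order conservative Coulomb systems, including identical point vortices, whose initial positions are independent with a common density. If this density is bounded, the empirical measure is known to have a deterministic limit, for all times when $d=2$ and for short times when $d\geq3$. We prove that boundedness cannot be replaced by any finite integrability exponent. For every $p<\infty$ we construct a density in $L^p(\R^d)$ for which, at every positive time, every limiting law of the empirical measure is free of atoms. Thus propagation of chaos fails instantly and along every subsequence. The result holds for $d=2$, and for $d\geq 3$ whenever the antisymmetric matrix defining the dynamics is nonzero and singular, in particular in all odd dimensions. The proof builds a self-similar chain of unstable three-vortex systems, which carries one bit of information from a bounded number of particles to the macroscopic scale in a time independent of the total number of particles.
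\end{abstract}

\maketitle

\section{Introduction}

\subsection{Coulomb systems}
Let $d\geq2$, let $\J\neq0$ be a real antisymmetric $d\times d$ matrix, and let $\g$ be the Coulomb potential, $-\Delta\g=\delta_0$. The subject of this article is the system
\begin{equation}\label{eq:sys}
\dot x_i=\frac1N\sum_{j\neq i}(\J\nabla\g)(x_i-x_j),\qquad x_i(0)=x_i^0\in\R^d,\qquad 1\leq i\leq N.
\end{equation}
It describes $N$ identical point vortices when $d=2$, and quasi-geostrophic point vortices when $d=3$. Both $\sum_{i\neq j}\g(x_i-x_j)$ and $\sum_i|x_i|^2$ are conserved, so distinct initial positions give a global solution.

Suppose that the $x_i^0$ are independent with density $\om^0$. The mean-field approximation predicts that the empirical measure $\om_N(t)\coloneqq\frac1N\sum_i\delta_{x_i(t)}$ forgets the sample as $N\to\infty$ and converges to a solution of
\begin{equation}\label{eq:pde}
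\partial_t\om+\nabla\cdot\big(\om\,\J\nabla\g\ast\om\big)=0,\qquad\om(0)=\om^0 .
\end{equation}
For $d=2$ this is the incompressible Euler equation. The existence of a deterministic limit is equivalent to propagation of chaos \cite{Sznitman}. We ask how rough $\om^0$ may be before the prediction fails.

\subsection{Prior results}
For $d=2$, Schochet \cite{Schochet} showed that subsequences converge to weak solutions. Serfaty \cite{Serfaty} proved convergence in every dimension when \eqref{eq:pde} has a bounded solution with Lipschitz velocity. Her method controls the modulated energy
\[
\mathfrak F_N(t)\coloneqq\iint_{x\neq y}\g(x-y)\,d(\om_N-\om)(t,x)\,d(\om_N-\om)(t,y).
\]
Rosenzweig then reached the scaling-critical space $L^\infty$, for all times if $d=2$ \cite{Ros2D} and for short times if $d\geq3$ \cite{Ros}. The latter result assumes that $\mathfrak F_N(0)$ decays like a power of $N$, as it does for independent samples. Later work treats other critical spaces \cite{HRS}, gradient flows with bounded density \cite{JQWZ}, and more general kernels \cite{NS}. These theorems leave open whether $L^\infty$ is a true threshold for the particle system.

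For the limiting equation in the plane, the threshold has recently been understood. Vishik \cite{Vishik} proved non-uniqueness with $L^p$ vorticity in the presence of a force. In 2026 the force was removed by Coiculescu \cite{Coi}, by Choi \cite{Choi}, and by Hou, Qin, Song and Zhang \cite{HQSZ}. Coiculescu's datum is nonnegative and belongs to every $L^p$ with $p<\infty$.

Non-uniqueness does not settle the question for \eqref{eq:sys}. Specially prepared configurations may approximate different solutions, while independent sampling might still select a single one. The opposite possibility, that vanishing microscopic noise leaves a random limit, is known as spontaneous stochasticity. It goes back to Lorenz \cite{Lorenz}, has been observed numerically for shear layers \cite{TBM}, and has been proved in multiscale models (see \cite{MM}). For particle systems, Han-Kwan and Nguyen \cite{HKN} showed that instabilities can spoil the mean-field approximation on times of order $\log N$. We know of no earlier result showing that \eqref{eq:sys} loses chaos at a fixed time from independent data with a density.

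\subsection{Overview of main results}
We assume throughout that
\begin{equation}\label{eq:H}
d=2\qquad\text{or}\qquad\det\J=0 .
\end{equation}
This is automatic when $d$ is odd. Let $\dBL$ be the bounded Lipschitz distance, which metrizes weak convergence on the space $\mathcal P(\R^d)$ of probability measures.

\begin{thm}[Main result I]\label{thm:main}
Assume \eqref{eq:H} and let $d<p<\infty$. There is a probability density $\om^0\in L^p(\R^d)$, smooth outside a discrete set and with finite moments of all orders, with the following property. If $x_1^0,x_2^0,\dots$ are independent with density $\om^0$, then for every $t>0$,
\begin{equation}\label{eq:main}
\lim_{r\to0}\ \limsup_{N\to\infty}\ \sup_{\mu\in\mathcal P(\R^d)}\PP\big(\dBL(\om_N(t),\mu)\leq r\big)=0 .
\end{equation}
\end{thm}

The laws of $\om_N(t)$ are tight because $\sum_i|x_i|^2$ is conserved. By \eqref{eq:main}, none of their limit points gives positive probability to any single measure. So no deterministic rule, based on \eqref{eq:pde} or otherwise, predicts the limit with positive probability.

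\begin{cor}[Main result II]\label{cor:main}
In the setting of Theorem \ref{thm:main}, the following hold for every $t>0$.
\begin{enumerate}[(i)]
\item The law of $(x_1(t),x_2(t))$ does not converge to a product $\mu\otimes\mu$ along any subsequence.
\item Almost surely, $|\mathfrak F_N(0)|=O(N^{-1/(d+2)})$ and yet $\om_N(t)$ has no weak-* limit.
\end{enumerate}
\end{cor}

\begin{remark}
Together with \cite{Ros2D,Ros}, this identifies $p=\infty$ as the exact threshold for mean-field convergence in the Lebesgue scale. By (ii), the counterexample meets the hypothesis on the modulated energy in \cite[Corollary 1.2]{Ros}. Hence $L^\infty$ cannot be relaxed to $L^p$ there, however short the time interval.
\end{remark}

\begin{remark}
Infinitely many singular points are used only to treat all times at once and to exclude all atoms. One singular point already destroys chaos. The density $\bar\om$ in \eqref{eq:ombar}, dilated to have mass one, is compactly supported, smooth away from the origin, and $O(|x|^{-d/p})$. By Proposition \ref{prop:key} and Lemma \ref{lem:prob}, on an interval of times a bounded observable of $\om_N(t)$ then falls in each of two separated ranges with probability bounded below uniformly for large $N$.
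\end{remark}

\begin{remark}
The density depends on $p$, and we do not identify the limiting laws. We also do not treat invertible $\J$ in even dimensions $d\geq4$. Assumption \eqref{eq:H} serves to keep different groups of particles apart.
\end{remark}

\subsection{Road map of proofs}
The datum is a chain of levels $k=1,2,\dots$ which become geometrically smaller and faster. Each level consists of three concentrated blobs near an unstable collinear relative equilibrium. When level $k+1$ leaves its equilibrium, or \emph{fires}, its quadrupole field perturbs level $k$, which fires later. The idea of a cascade of instabilities from small to large scales is due to \cite{Lorenz} at a heuristic level, and cascades of vortices are used in \cite{Choi,HQSZ}. We use no result of those papers. The passage to independent particles requires two further ingredients.

The first is a cascade that \emph{remembers}. We compute the firing time of level $k$ from that of level $k+1$, and tune the chain so that this map has two attracting fixed points. A level can then fire ``early'' or ``late'', and it passes this bit on to the next. Errors are corrected at each level, so they do not accumulate over the roughly $\log N$ levels that the particles populate.

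The second is uniformity in the number of particles. A blob may contain any number of particles, and a single stray one could ruin a much smaller level. We control each blob through its center and variance, as Marchioro and Pulvirenti \cite{MP} do for concentrated vorticity. Strays are excluded in the plane by a confinement lemma that is uniform in $N$, and in higher dimensions by a conserved coordinate.

Randomness enters at a depth where only a bounded number of particles remain. There, any prescribed occupation numbers have probability bounded below, so either value of the bit is written with probability at least $c>0$. Independent copies of the chain then give \eqref{eq:main}.

\subsection{Organization of article}
Section \ref{sec:pre} contains notation and the confinement estimates. Section \ref{sec:three} analyzes one level. Section \ref{sec:key} proves Proposition \ref{prop:key}, the deterministic statement that the chain transmits a bit. Section \ref{sec:MR} deduces the main results.

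\section{Preliminaries}\label{sec:pre}

\subsection{Basic Notation}
After an orthogonal change of coordinates and a dilation, we may assume that $\J\nabla\g=K$, where
\[
K(x)=\frac{\A x}{|x|^d},\qquad\A^{\top}=-\A,\qquad\A e_1=e_2,\qquad\A e_2=-e_1,
\]
and $\A e_d=0$ if $d\geq3$. Let $E=\operatorname{span}(e_1,e_2)$. Put $\bn=0$ if $d=2$ and $\bn=e_d$ if $d\geq3$, and set $\be=e_1+\bn$. The \emph{height} of $x$ is $\mathsf h(x)=x\cdot e_1$ if $d=2$ and $\mathsf h(x)=x\cdot e_d$ if $d\geq3$. Thus $\mathsf h(\be)=1$.

Fix a smooth $\chi$ equal to $0$ on $[0,\frac12]$ and to $1$ on $[1,\infty)$. The truncated kernels $K_\ell(x)=\chi(|x|/\ell)K(x)$ satisfy
\begin{equation}\label{eq:trunc}
\|\nabla^jK_\ell\|_{L^\infty}\lesssim_j\ell^{1-d-j}.
\end{equation}
Constants denoted by $C$ or implicit in $\lesssim$ and $O(\cdot)$ depend only on $d$ and $\J$, and on the number $q$ once it is fixed in Section \ref{ssec:resp}.

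\subsection{Groups of Particles}
We consider finite collision-free systems of particles with weights. A particle is identified with its position $x=x(t)$, has a weight $w_x>0$, and obeys
\begin{equation}\label{eq:wsys}
\dot x=\sum_{x'\neq x}w_{x'}K(x-x')+v_x(t),
\end{equation}
where $v_x$ is continuous and $v_x\cdot\bn=0$. If $d\geq3$, the height of every particle is therefore constant.

A \emph{group} $U$ is a nonempty set of particles. Its mass $m(U)$, center $X(U)$ and spread $\vs(U)$ are given by
\[
m(U)=\sum_{x\in U}w_x,\qquad X(U)=\frac1{m(U)}\sum_{x\in U}w_xx,\qquad\vs(U)^2=\frac1{m(U)}\sum_{x\in U}w_x|x-X(U)|^2.
\]
The \emph{external velocity} $v_x^U$ of $x\in U$ is $\dot x$ minus the contribution of the particles of $U$. We say that $U$ has \emph{strain at most $L$} if $|v^U_x-v^U_{x'}|\leq L|x-x'|$ for all $x,x'\in U$. By \eqref{eq:trunc}, particles of total mass $M$ at distance at least $\ell$ from $U$ contribute $O(M\ell^{-d})$ to its strain.

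\begin{lemma}\label{lem:var}
The velocity of $X(U)$ is the weighted mean of the external velocities. If $U$ has strain at most $L$ on $[0,t]$, then its spread grows by at most the factor $e^{Lt}$.
\end{lemma}
\begin{proof}
Since $K$ is odd and $x\cdot K(x)=0$, internal interactions change neither $X(U)$ nor $\vs(U)$. Hence
\[
\frac d{dt}\vs(U)^2=\frac1{m(U)^2}\sum_{x,x'\in U}w_xw_{x'}(x-x')\cdot(v_x^U-v^U_{x'})\leq2L\vs(U)^2.\qedhere
\]
\end{proof}

In the plane we can control every particle. Confinement estimates for bounded vorticity are classical \cite{MP,ISG}. To obtain one for atomic measures, we combine the symmetrization used by Schochet \cite{Schochet} with a De Giorgi iteration.

\begin{lemma}\label{lem:conf}
Let $d=2$. For each $\Gamma\geq1$ there is $\vartheta(\Gamma)>0$ with the following property. Suppose that $U$ has strain at most $L$ on $[0,t_*]$ and that $(L+m(U)R^{-2})t_*\leq\Gamma$. If all particles of $U$ start within $\vartheta(\Gamma)R$ of $X(U)$, then they remain within $R$ of $X(U)$ on $[0,t_*]$.
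\end{lemma}
\begin{proof}
Rescale so that $R=t_*=1$, whence $L,m(U)\leq\Gamma$. Use the frame in which $X(U)=0$, and let $\mu_t$ be the distribution of the mass of $U$, normalized to have total mass one. The spread is at most $\vs\coloneqq\vartheta e^\Gamma$, and the external velocity at $x$ has size at most $\Gamma(|x|+\vs)$. Define
\[
h=\tfrac12e^{-3\Gamma},\quad\varrho(t)=2he^{3\Gamma t},\quad\varrho_k(t)=\varrho(t)-2^{-k}h,\quad a_k=\sup_{0\leq t\leq1}\mu_t(|x|>\varrho_k(t)).
\]
Since $\varrho\leq1$, it suffices to prove $a_k\leq\theta8^{-k}$ for all $k\geq0$. We take $\theta$ small in terms of $\Gamma$, and then $\vartheta$ small. For $k=0,1$ the bound follows from Chebyshev's inequality.

Assume it holds up to $k+1$. Let $\varphi(t,x)$ be a smooth nondecreasing function of $|x|-\varrho(t)$ that equals $0$ for $|x|\leq\varrho_{k+1}$, equals $1$ for $|x|\geq\varrho_{k+2}$, and satisfies $|\nabla^2\varphi|\lesssim4^kh^{-2}$. Let $x\in\operatorname{supp}\nabla\varphi$. The radial component at $x$ of $K(x-x')$ is bounded both by $|x'||x-x'|^{-2}$ and by $|x-x'|^{-1}$. So the particles with $|x'|\leq\varrho_0$ induce a radial velocity of at most $4\Gamma\vs h^{-2}$. Those with $\varrho_j<|x'|\leq\varrho_{j+1}$, where $j<k$, induce at most $\Gamma a_j2^{j+2}h^{-1}$. Together with the external velocity, the total is at most
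\[
4\Gamma\vs h^{-2}+6\Gamma\theta h^{-1}+\Gamma(\varrho+\vs)\leq3\Gamma\varrho=\dot\varrho .
\]
These terms and $\partial_t\varphi$ therefore make a nonpositive contribution to $\frac d{dt}\int\varphi\,d\mu_t$. Only pairs with both particles outside the radius $\varrho_k$ remain. Symmetrizing, we get
\[
\frac d{dt}\int\varphi\,d\mu_t\leq\frac\Gamma2\iint_{\substack{|x|,|x'|>\varrho_k\\x\neq x'}}\frac{|\nabla\varphi(x)-\nabla\varphi(x')|}{|x-x'|}\,d\mu_t\,d\mu_t\lesssim\Gamma4^kh^{-2}a_k^2 .
\]
The integral $\int\varphi\,d\mu_t$ vanishes at $t=0$. Thus $a_{k+2}\leq C\Gamma h^{-2}\theta^216^{-k}\leq\theta8^{-k-2}$.
\end{proof}

\begin{lemma}\label{lem:sep}
There is $\vartheta_0>0$ with the following property. Let $U$ have mass at most $M$ and strain at most $L$ on $[0,t_*]$. Suppose $U$ is partitioned into groups $U_a$ that start within $\vartheta_0D$ of points $z_a\be$, where $|z_a-z_b|\geq D$ for $a\neq b$, and suppose that
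\[
\Theta\coloneqq(L+MD^{-d})t_*\leq\vartheta_0 .
\]
Then the following hold on $[0,t_*]$.
\begin{enumerate}[(i)]
\item Distinct groups are at distance at least $D/2$. Each has strain at most $L+CMD^{-d}$, and its spread at most doubles.
\item $X(U_a)-X(U_b)$ differs from its initial value by $O(\Theta|z_a-z_b|)$.
\item If the external velocities of $U$ vanish, then $|\mathsf h(x)-z_a|\leq D/4$ for all $x\in U_a$.
\end{enumerate}
\end{lemma}
\begin{proof}
Work on the maximal interval on which the groups are at distance at least $D/2$. The bounds on strain and spread follow from \eqref{eq:trunc} and Lemma \ref{lem:var}. The vector $Y=X(U_a)-X(U_b)$ satisfies $|\dot Y|\leq L(|Y|+D)+CMD^{1-d}$, which gives (ii). If $d\geq3$, heights are constant, and this gives both (iii) and a distance strictly greater than $D/2$. If $d=2$, Lemma \ref{lem:conf} with $\Gamma=1$ keeps each group within $D/8$ of its center. By (ii), the distance is again strictly greater than $D/2$. In the situation of (iii), each center moves by $O(\Theta D)$, which proves (iii). In both cases the interval is all of $[0,t_*]$.
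\end{proof}

\section{The Three-Particle System}\label{sec:three}

\subsection{Setup}
Take three particles with weights $1+\beta$, $1$, $1-\beta$. Let $y=(y_+,y_-)$ be the positions of the first and third relative to the second. Then $y'=f(y)+\beta f^1(y)$, where
\[
f_\pm(y)=2K(y_\pm)+K(y_\pm-y_\mp)+K(y_\mp),\qquad f^1_\pm(y)=\pm\big[K(y_\pm)-K(y_\pm-y_\mp)-K(y_\mp)\big].
\]
For $\beta=0$ the flow conserves
\[
\mathcal H(y)=\g(y_+)+\g(y_-)+\g(y_+-y_-),\qquad\mathcal I(y)=|y_+|^2+|y_-|^2+|y_+-y_-|^2 .
\]
Let $\bar y=(\be,-\be)$. The set $\cY=\{|\mathcal H-\mathcal H(\bar y)|\leq1,\ \mathcal I\leq\mathcal I(\bar y)+1\}$ is compact, and on it the three mutual distances are at least $4c_0$ for some $c_0\in(0,\frac14)$. From now on we replace $K$ by $K_{c_0}$ in $f$ and $f^1$. This changes nothing on $\cY$ and makes all derivatives bounded. Let $C_1$ be a Lipschitz constant for $f+\beta f^1$ valid for all $|\beta|\leq1$.

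Set $\Omega=(1+2^{1-d})|\be|^{-d}$ and $R_\tau=e^{\Omega\tau\A}$. Then $R_\tau\bar y$ is a solution for $\beta=0$. In the rotating variable $\xi=R_{-\tau}y-\bar y$, the equation with $\beta=0$ reads
\[
\xi'=\cF(\xi)\coloneqq f(\bar y+\xi)-\Omega\A(\bar y+\xi),\qquad\cF(0)=0 .
\]
Let $\cL=\nabla\cF(0)$. The instability recorded next is classical for $d=2$ (see \cite{Aref}).

\begin{lemma}\label{lem:lin}
The matrix $\cL$ has a simple eigenvalue $\gamma>0$, and all its other eigenvalues have nonpositive real part. There are $\phi\in E$ and $\psi\in E+\R\bn$, neither orthogonal to $e_2$, such that $\Phi=(\phi,\phi)$ and $\fa(\xi)=\psi\cdot(\xi_++\xi_-)$ satisfy
\[
\cL\Phi=\gamma\Phi,\qquad\fa\circ\cL=\gamma\fa,\qquad\fa(\Phi)=1 .
\]
The numbers $\cm=\gamma^{-1}\fa(f^1(\bar y))$ and $\cp=-\fa((\be,\be))$ are nonzero and have the same sign.
\end{lemma}
\begin{proof}
We have $\nabla K(\pm\be)=|\be|^{-d}(\A-d|\be|^{-2}e_2\be^\top)$ and $\nabla K(\pm2\be)=2^{-d}\nabla K(\be)$. Hence $\cL$ acts on $\xi_+-\xi_-$ by the nilpotent matrix $-\Omega d|\be|^{-2}e_2\be^\top$. It acts on $\xi_++\xi_-$ by
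\[
\mathcal M=\alpha_1\A-\alpha d|\be|^{-2}e_2\be^\top,\qquad\alpha=3|\be|^{-d},\qquad\alpha_1=\alpha-\Omega\in(0,\alpha).
\]
The plane $E$ is invariant, with $\mathcal Me_2=-\alpha_1e_1$ and $\mathcal Me_1=-\alpha_2e_2$. Here $\alpha_2=\alpha d|\be|^{-2}-\alpha_1$ is positive because $d>|\be|^2$. So $\mathcal M|_E$ has eigenvalues $\pm\gamma$ with $\gamma=\sqrt{\alpha_1\alpha_2}$, and its eigenvectors are not orthogonal to $e_2$. On $\R^d/E$, the matrix $\mathcal M$ acts as $\alpha_1\A$, which has imaginary spectrum.

Let $\phi$ and $\psi$ be right and left eigenvectors for $\gamma$ with $2\psi\cdot\phi=1$. The subspace $(E+\R\bn)^\perp$ is invariant with imaginary spectrum, so $\psi\in E+\R\bn$. Since $\gamma\psi\cdot e_1=-\alpha_2\psi\cdot e_2$ and $\psi\cdot\phi\neq0$, we have $\psi\cdot e_2\neq0$. Finally, $f^1_\pm(\bar y)=(2-2^{1-d})|\be|^{-d}e_2$ and $\mathcal M\be=(\alpha_1-\alpha d)e_2$. Therefore
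\[
\gamma\cm=2(2-2^{1-d})|\be|^{-d}\,\psi\cdot e_2,\qquad\gamma\cp=2(\alpha d-\alpha_1)\,\psi\cdot e_2 .\qedhere
\]
\end{proof}

With $\Pi\xi=\xi-\fa(\xi)\Phi$, the lemma gives
\begin{equation}\label{eq:semi}
\|e^{\tau\cL}\|\lesssim e^{\gamma\tau},\qquad\|e^{\tau\cL}\Pi\|\lesssim(1+\tau)^{2d}\qquad(\tau\geq0).
\end{equation}
The subspace $E\times E$ is invariant under $\xi'=\cF(\xi)$. By the unstable manifold theorem, there is a solution $\xi^u:\R\to E\times E$ with
\begin{equation}\label{eq:unst}
\xi^u(\tau)=e^{\gamma\tau}\Phi+O(e^{2\gamma\tau})\qquad\text{as }\tau\to-\infty .
\end{equation}
The values of $\mathcal H$ and $\mathcal I$ at $\bar y+\xi^u$ equal those at $\bar y$. In particular, $|\xi^u(\tau)|\lesssim\min(1,e^{\gamma\tau})$.

\subsection{The Response Function}\label{ssec:resp}
The second moment of three unit weights about their center is
\[
Q(y)=\tfrac13\big(y_+^{\otimes2}+y_-^{\otimes2}+(y_+-y_-)^{\otimes2}\big).
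\]
Set $\Delta(\sigma)=Q(\bar y+\xi^u(\sigma))-Q(\bar y)$. For a symmetric tensor $Q$, define
\[
\cT_\tau(Q)=\tfrac12\,R_\tau\psi\cdot\nabla^4K(-\be)[Q,R_\tau\be,R_\tau\be].
\]
We shall see that this is the forcing of the unstable mode by a distant quadrupole $Q$. For $0<q<1$, put
\begin{align*}
\cR_0&=\int_0^\infty e^{-\gamma\tau}\,\cT_\tau\big(Q(R_{\tau/q}\bar y)\big)\,d\tau,\\
\cR(s)&=q\int_\R e^{-\gamma q\sigma}\,\cT_{q\sigma}\big(R_\sigma\Delta(\sigma-s)R_\sigma^\top\big)\,d\sigma .
\end{align*}
The second integral converges because $|\Delta(\sigma)|\lesssim\min(1,e^{\gamma\sigma})$.

\begin{lemma}\label{lem:resp}
There are arbitrarily small rational $q>0$ for which $\cR$ has critical points $s_1<s_2$ with $\cR(s_1)>0>\cR(s_2)$.
\end{lemma}
\begin{proof}
Let $\bff=\frac12(e_1-\ii e_2)$ and $z=x_1+\ii x_2$. The projection of $x$ onto $E$ is $z\bff+\bar z\bar\bff$, and we have $R_\tau\bff=e^{\ii\Omega\tau}\bff$ and $\bff\cdot\nabla=\partial_z$. Expand $\Delta$ in tensor products of $\bff,\bar\bff,\bn$. The rotation-invariant components vanish, because $\xi^u\in E\times E$ and $\mathcal I$ is conserved. Hence $R_\sigma\Delta R_\sigma^\top$ contains only the harmonics $e^{\ii l\Omega\sigma}$ with $l=\pm1,\pm2$. Also, $\cT_\tau$ is a trigonometric polynomial of degree at most $3$ in $\Omega\tau$. Shifting $\sigma$ by $s$ gives
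\[
e^{\gamma qs}\cR(s)=\sum_{l=\pm1,\pm2}\ \sum_{|j|\leq3}c_{l,j}\,e^{\ii\Omega(l+jq)s}.
\]
For $q<\frac16$ these frequencies are distinct and nonzero.

Let $\Delta_2$ be the coefficient of $\bff\otimes\bff$ in $\Delta$. Then
\[
c_{2,3}=\frac q2\,(\psi\cdot e_1+\ii\,\psi\cdot e_2)\;\partial_z^4(\bff\cdot K)(-\be)\int_\R e^{-q(\gamma-3\ii\Omega)\sigma}e^{2\ii\Omega\sigma}\Delta_2(\sigma)\,d\sigma .
\]
Since $\bff\cdot K=-\frac\ii2\bar z|x|^{-d}$, the derivative $\partial_z^4(\bff\cdot K)$ is a nonzero multiple of $\bar z^5|x|^{-d-8}$. It does not vanish at $-\be$.

Next, let $z_\pm$ be the complex coordinates of $\bar y+\xi^u$. Then
\[
\Delta_2=\tfrac13\big(z_+^2+z_-^2+(z_+-z_-)^2\big)-2,\qquad\tfrac13\big(|z_+|^2+|z_-|^2+|z_+-z_-|^2\big)=2 .
\]
So $\Delta_2$ can vanish only when $z_\pm$ are real. By \eqref{eq:unst} and $\phi\cdot e_2\neq0$, we get $\Delta_2\not\equiv0$. The two-sided Laplace transform of $e^{2\ii\Omega\sigma}\Delta_2(\sigma)$ is thus holomorphic and not identically zero in the strip where the real part lies in $(0,\gamma)$. It follows that $c_{2,3}\neq0$ except for isolated values of $q\in(0,1)$.

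For any other rational $q<\frac16$, the real function $e^{\gamma qs}\cR(s)$ is periodic, nonzero, and of mean zero. Take for $s_1$ a maximum point of $\cR$ in a component of $\{\cR>0\}$, and for $s_2$ a minimum point in a later component of $\{\cR<0\}$.
\end{proof}

Fix such a $q$, so small that
\begin{equation}\label{eq:q}
20(3d+7)(2C_1+\gamma)\,q<\gamma .
\end{equation}
Let $b_0\in\R$ and $b_1>0$ solve the two equations $e^{-\gamma s_i}=b_0+b_1\cR(s_i)$, $i=1,2$. The map
\[
F(s)=-\gamma^{-1}\log\big(b_0+b_1\cR(s)\big)
\]
satisfies $F(s_i)=s_i$ and $F'(s_i)=0$. We may therefore fix $\delta>0$ such that the intervals $I_i=[s_i-\delta,s_i+\delta]$ are disjoint and
\begin{equation}\label{eq:trap}
|F(s)-s_i|\leq\delta/2\qquad\text{for all }s\in I_i .
\end{equation}

\subsection{Amplification}
Three parameters remain, and they are chosen in the following order. First, $S$ is large. Next, $T\geq S$ is large, subject to $\Omega T,\,\Omega qT\in2\pi\Z$. The symbol $o(1)$ refers to $T\to\infty$ with $S$ fixed. Define $\kappa$ and $\eta$ by
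\begin{equation}\label{eq:kappa}
\kappa=b_1e^{-\gamma(1-q)T}=q^{-1}\eta^{3d+7}.
\end{equation}
By \eqref{eq:q}, for every fixed $j$,
\begin{equation}\label{eq:small}
T^je^{(2C_1+\gamma)q(T+S)}=o(\eta^{-1/10}).
\end{equation}
Last, $\ep>0$ is small. We write $C_T$ for constants that may also depend on $S$ and $T$, and we always assume $C_T\ep\leq\kappa^2$.

\begin{lemma}\label{lem:amp}
Let $s\in I_1\cup I_2$. Suppose that $\zeta'=\cF(\zeta)+h+\cE$ on $[0,T+S]$, where $|\zeta(0)|\lesssim\kappa$, $|\fa(h)|\lesssim\kappa$, $|h|\lesssim\kappa/\eta$, and
\begin{equation}\label{eq:E}
|\cE(\tau)|\leq\eta^{3/2}\Big(\frac\kappa\eta+\sup_{[0,\tau]}|\zeta|\Big).
\end{equation}
Suppose also that
\begin{equation}\label{eq:A}
\mathcal A\coloneqq\fa(\zeta(0))+\int_0^{T+S}e^{-\gamma\tau}\fa(h(\tau))\,d\tau=e^{-\gamma(T+s)}.
\end{equation}
If $T$ is large, then $|\zeta(\tau)-\xi^u(\tau-T-s)|\leq T^{-1}e^{\gamma(\tau-T)}+\eta/2$ on $[0,T+S]$.
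\end{lemma}
\begin{proof}
Let $\theta(\tau)=\zeta(\tau)-\xi^u(\tau-T-s)$, and set
\[
u(\tau)=e^{\gamma(\tau-T)},\qquad\varpi(\tau)=u(\tau)+\kappa\eta^{-5/4},\qquad\Theta(\tau)=\sup_{[0,\tau]}\frac{|\theta|}{\varpi}.
\]
Initially $\Theta=o(1)$. As long as $\Theta\leq1$, we have $|\zeta|\lesssim\varpi$, and so
\[
\theta'=\cL\theta+h+O(\eta^{3/2}\varpi)+O(\varpi^2\Theta).
\]
We estimate the terms of Duhamel's formula using \eqref{eq:semi}.

By \eqref{eq:unst} and \eqref{eq:A}, $\theta(0)=\zeta(0)-\mathcal A\Phi+O(e^{-2\gamma T})$. The last term contributes $O(e^{-\gamma T}u)$. The contributions of $\zeta(0)-\mathcal A\Phi$ and of $h$ have total $\Phi$-component
\[
-\int_\tau^{T+S}e^{\gamma(\tau-\sigma)}\fa(h(\sigma))\,d\sigma=O(\kappa),
\]
and total $\Pi$-component $O(T^{2d+1}\kappa/\eta)$.

Since $\kappa e^{\gamma T}=b_1e^{\gamma qT}$, the term $O(\eta^{3/2}\varpi)$ contributes at most $C(\eta^{3/2}T+\eta^{1/4}e^{\gamma qT})u$. The term $O(\varpi^2\Theta)$ contributes at most
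\[
Cu(\tau)\Big(\int_0^\tau u\,\Theta\,d\sigma+\kappa\eta^{-5/2}e^{\gamma qT}\Big).
\]
By \eqref{eq:small}, these bounds give $\Theta(\tau)\leq C\eta^{1/10}+C\int_0^\tau u\,\Theta\,d\sigma$. We have $\int_0^{T+S}u\leq e^{\gamma S}/\gamma$, so Gronwall's inequality yields $\Theta\leq T^{-1}$ for large $T$. This closes the continuity argument and proves the lemma.
\end{proof}

\section{Key Proposition}\label{sec:key}
Set $\rho=\eta^2$ and $\nu=\rho^d/q$. Level $j$ has size $r_j$, distance $D_j$ to the next level, rate $\Lambda_j$, mass scale $m_j$ and lifetime $t_j$, given by
\[
r_j=\rho^j,\qquad D_j=\frac{r_j}\eta,\qquad\Lambda_j=q^{-j},\qquad m_j=\Lambda_jr_j^d=\nu^j,\qquad t_j=\frac{T+S}{\Lambda_j}.
\]
The mass of all deeper levels is $M_j=3\sum_{l>j}m_l=M_0\nu^j$. We shall use the identities
\begin{equation}\label{eq:scales}
m_jD_j^{-d}=\eta^d\Lambda_j,\qquad m_{j+1}r_{j+1}^2D_j^{-d-2}=\Lambda_j\kappa/\eta .
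\end{equation}
Given a number $\beta_j$, the three sites of level $j$ are
\[
P_{j,0}=-\frac{D_j}{1-\rho}\,\be,\qquad P_{j,\pm1}=P_{j,0}+r_j(\pm1-\beta_j-\beta_\circ)\,\be,\qquad\beta_\circ=\frac{M_j}{2\eta m_j}=O(\eta^3).
\]
Thus $P_{j+1,0}-P_{j,0}=D_j\be$. The shift $\beta_j+\beta_\circ$ is chosen so that
\begin{equation}\label{eq:center}
\sum_{\iota\in\{-1,0,1\}}m_j(1+\iota\beta_j)P_{j,\iota}+M_jP_{j+1,0}=M_{j-1}P_{j,0}.
\end{equation}

\begin{mydef}\label{def:chain}
Let $\beta_1,\dots,\beta_n$ (position parameters) and $\tb_1,\dots,\tb_n$ (mass parameters) have modulus at most $2\eta^{7/4}$. A \emph{chain of depth $n$} is a solution of \eqref{eq:wsys} on $[0,t_1]$ whose particles are divided into groups, called blobs, $B_{j,\iota}$ ($1\leq j\leq n$, $\iota\in\{-1,0,1\}$) and $B_{n+1,0}$, such that:
\begin{enumerate}[(C1)]
\item the particles of $B_{j,\iota}$ start within $\ep r_j$ of $P_{j,\iota}$;
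\item the mass of each blob is within a fraction $\ep$ of its \emph{nominal mass}, which is $m_j(1+\iota\tb_j)$ for $j\leq n$ and $M_n$ for $B_{n+1,0}$;
\item the whole system has strain at most $\ep$.
\end{enumerate}
\end{mydef}

Define the observable
\[
\cO(t)=\sum_{x,x'}w_xw_{x'}\,\varphi\big(x(t)-x'(t)\big),\qquad\varphi(x)=\min\big(|x\cdot e_2|/r_1,\,1\big).
\]

\begin{prop}\label{prop:key}
For all large $S$, then all large admissible $T$, and then all small $\ep$, there exist sequences $(\beta_k)$, $(\beta_k^{(1)})$, $(\beta_k^{(2)})$, a nonempty open interval $\mathcal W\subset(0,t_1)$, and numbers $\theta_1>\theta_2$ with the following property. Say that a chain of depth $n$ has \emph{type} $i\in\{1,2\}$ if its position parameters are $\beta_1,\dots,\beta_n$ and its mass parameters are $\beta_1,\dots,\beta_{n-1},\beta_n^{(i)}$. Then for all $t\in\mathcal W$,
\[
\cO(t)\geq\theta_1\ \text{ for every chain of type }1,\qquad\cO(t)\leq\theta_2\ \text{ for every chain of type }2 .
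\]
\end{prop}

The two types differ only in the masses of the deepest triple. All estimates below are uniform in the level, the depth, and the number of particles. The proof has five steps: separation, tuning, reduction, transmission, and conclusion.

We write $U_j$ for the union of the three blobs of level $j\leq n$, and $V_j$ for the union of all deeper blobs. We also set
\[
X_{j,\iota}=X(B_{j,\iota}),\qquad y_j=r_j^{-1}\big(X_{j,1}-X_{j,0},\ X_{j,-1}-X_{j,0}\big),\qquad\xi_j(\tau)=R_{-\tau}\,y_j(\tau/\Lambda_j)-\bar y .
\]

\subsection{Step 1: Separation}
\begin{lemma}\label{lem:apriori}
For every chain of depth $n$, every $j\leq n$ and every $t\leq t_j$, the following hold.
\begin{enumerate}[(i)]
\item $U_j$ and $V_j$ are at distance at least $D_j/2$, and each has strain $O(\eta^d\Lambda_j)$.
\item The blobs of level $j$ are at mutual distance at least $c_0r_j$, and $y_j\in\cY$.
\item $\vs(B_{j,\iota})\leq C_T\ep r_j$ and $\vs(V_j)\lesssim r_{j+1}$. If $j=n$, then $\vs(V_n)\lesssim\ep r_{n+1}$.
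\item $X(V_j)-X_{j,0}=D_j(\be+O(\eta))$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use induction on $j$. By the separation at the preceding levels, (C3) and \eqref{eq:scales}, the group $U_j\cup V_j$ has strain at most $\ep+C\sum_{l<j}\eta^d\Lambda_l\lesssim\eta^d\Lambda_j$. Initially, $U_j$ and $V_j$ lie within $O(\eta D_j)$ of $P_{j,0}$ and $P_{j+1,0}$ respectively. Lemma \ref{lem:sep} applies with $D=D_j$ and $\Theta=O(\eta^dT)$. It gives (i), and also $X(V_j)-X(U_j)=D_j(\be+O(\eta))$.

At time $0$, all but a fraction $O(\nu)$ of the mass of $V_j$ lies within $O(r_{j+1})$ of $P_{j+1,0}$. The rest lies within $O(D_{j+1})$. Since $\nu D_{j+1}^2\lesssim\eta^2r_{j+1}^2$, and since the spread at most doubles, we obtain the bounds on $\vs(V_j)$.

As long as (ii) holds, each blob of level $j$ has strain $O(\Lambda_j)$. Lemma \ref{lem:var} then gives $\vs(B_{j,\iota})\leq C_T\ep r_j$, and consequently $\Lambda_j^{-1}\dot y_j=f(y_j)+O(\eta)$. So $\mathcal H(y_j)$ and $\mathcal I(y_j)$ stay within $O(\eta T)$ of their values at $\bar y$, and $y_j$ stays in the interior of $\cY$. If $d\geq3$, the heights keep the blobs at least $r_j/2$ apart. If $d=2$, we apply Lemma \ref{lem:conf} with $R=c_0r_j$ and $\Gamma=O(T)$, which is possible for small $\ep$. It keeps the blobs at least $2c_0r_j$ apart. Hence (ii) persists up to time $t_j$. Finally, (iv) follows because $X(U_j)-X_{j,0}=O(r_j)$.
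\end{proof}

\subsection{Step 2: Tuning}
We choose the parameters inductively. Suppose that $\beta_1,\dots,\beta_{k-1}$ are known. For $|\beta|\leq\eta^{7/4}$, consider the \emph{exact chain} of depth $k$ whose position and mass parameters are both $\beta_1,\dots,\beta_{k-1},\beta$. In this chain each blob is a single particle of nominal mass starting exactly at its site, and all $v_x$ vanish.

\begin{lemma}\label{lem:tune}
There is $\beta=\beta_k^*\in[-\eta^{7/4},\eta^{7/4}]$ for which the exact chain satisfies $|\xi_k|\lesssim\eta^{5/3}$ on $[0,T+S]$.
\end{lemma}
\begin{proof}
Write $\xi=\xi_k$. By Lemma \ref{lem:apriori}(i), as long as $|\xi|\leq\eta$ we have
\[
\xi'=\cL\xi+\beta f^1(\bar y)+O(\eta^2),\qquad\xi(0)=-\beta(\be,\be)+O(\eta^3).
\]
Then \eqref{eq:semi} gives $|\Pi\xi|\lesssim T^{2d+1}\eta^{7/4}=o(\eta^{5/3})$. So $|\xi|\lesssim\eta^{5/3}$ until $|\fa(\xi)|$ first reaches $\eta^{5/3}$. Up to that time,
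\[
\fa(\xi)'=\gamma\fa(\xi)+O(\eta^{7/4}),\qquad\fa(\xi(\tau))=e^{\gamma\tau}\big[(\cp+\cm)\beta+O(\eta^2)\big]-\cm\beta .
\]
Let $\mathcal U_\pm$ be the set of $\beta$ for which this first time is less than $T+S$ and $\fa(\xi)=\pm\eta^{5/3}$ at that time. By the first formula the crossing is transversal, so these disjoint sets are relatively open. By the second formula, since $\cp+\cm\neq0$ and $e^{\gamma T}\eta^{7/4}\to\infty$, each of them contains an endpoint of $[-\eta^{7/4},\eta^{7/4}]$. They cannot cover this interval, and any remaining $\beta$ will do.
\end{proof}

We call the exact chain with $\beta=\beta_k^*$ the \emph{reference chain} of depth $k$, and mark its quantities with a star. Define $\beta_k$ and $\beta_k^{(i)}$ by
\begin{align}
(\cp+\cm)(\beta_k-\beta_k^*)&=b_0e^{-\gamma T}-\kappa\cR_0,\label{eq:beta}\\
\cp(\beta_k-\beta_k^*)+\cm(\beta_k^{(i)}-\beta_k^*)&=e^{-\gamma(T+s_i)}.\label{eq:betai}
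\end{align}
These numbers are within $O(\kappa)$ of $\beta_k^*$, so they have modulus at most $2\eta^{7/4}$ and the induction continues.

\subsection{Step 3: Reduction}
Fix a chain of type $i$ and depth $n$, and a level $k\leq n$. Primes denote derivatives in $\tau=\Lambda_kt\in[0,T+S]$. For $j\leq k$, the field that $V_k$ generates on level $j$ differs from that of a point mass by
\[
G_j(x)=\sum_{x'\in V_k}w_{x'}\big[K_{D_j/2}(x-x')-K_{D_j/2}(x-X(V_k))\big].
\]
The first-order Taylor term sums to zero. So \eqref{eq:trunc}, \eqref{eq:scales} and Lemma \ref{lem:apriori}(iii) give, for $0\leq l\leq3$,
\begin{equation}\label{eq:G}
\|\nabla^lG_j\|_{L^\infty}\lesssim M_k\vs(V_k)^2D_j^{-d-1-l}\lesssim\Lambda_k\frac\kappa\eta D_j^{1-l}.
\end{equation}
Define $H=(H_+,H_-)$ by
\[
H_\pm=\frac{G_k(X_{k,0}\pm r_kR_\tau\be)-G_k(X_{k,0})}{\Lambda_kr_k}.
\]

\begin{lemma}\label{lem:red}
The difference $\zeta=\xi_k-\xi_k^*$ satisfies $\zeta(0)=-(\beta_k-\beta_k^*)(\be,\be)+O(\ep)$ and
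\[
\zeta'=\cF(\zeta)+(\tb_k-\beta_k^*)f^1(\bar y)+R_{-\tau}H+\cE,
\]
where $\cE$ obeys \eqref{eq:E}.
\end{lemma}
\begin{proof}
The initial value follows from (C1). Let $Z_j=X_{j,0}$ for $j\leq k$, let $Z_{k+1}=X(V_k)$, and put $z_j=(Z_{j+1}-Z_j)/D_j$. Up to translation, the centers are described by $y=y_k$ and
\[
W=(y_1,\dots,y_{k-1},z_1,\dots,z_k),\qquad\|W\|=\max\Big(\max_{j<k}|y_j|,\ \max_{j<k}|z_j|,\ \nu|z_k|\Big).
\]
All these coordinates are $O(1)$ by Lemma \ref{lem:apriori}.

\emph{Point masses.} Place the nominal masses at the points $X_{j,\iota}$, $j\leq k$, and place the mass $M_k$ at $Z_{k+1}$, which we count as level $k+1$. Let two points of level $j$ interact through $K_{c_0r_j}$, and let points of levels $j<l$ interact through $K_{D_j/2}$. This system has the form
\begin{equation}\label{eq:skel}
y'=f(y)+\tb_kf^1(y)+\mathcal P(y,W),\qquad W'=\mathcal V(y,W,\tb_k).
\end{equation}
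We claim that for coordinates of size $O(1)$,
\begin{align}
|\mathcal P(y,W)-\mathcal P(y^*,W^*)|&\lesssim\eta^d\big(|y-y^*|+\|W-W^*\|\big),\label{eq:LipP}\\
\|\mathcal V(y,W,\tb_k)-\mathcal V(y^*,W^*,\beta_k^*)\|&\leq2C_1q\|W-W^*\|+C\big(|y-y^*|+|\tb_k-\beta_k^*|\big).\label{eq:LipV}
\end{align}
The vector joining points of levels $j<l$, divided by $D_j$, is a linear function of the coordinates whose coefficients have absolute sum $O(1)$. The following bounds therefore apply both to the size of each term and to its Lipschitz constant in the unweighted maximum norm.
\begin{enumerate}[(a)]
\item In $\dot y_j$, level $j$ contributes $\Lambda_j(f+\tb_jf^1)(y_j)$. A source of mass $m$ on a level $l\neq j$ acts through the difference of one smooth field at two points. Writing this difference as an integral of the gradient gives the bound $CmD_{\min(j,l)}^{-d}$. By \eqref{eq:scales}, these bounds sum to $O(\eta^d\Lambda_j)$.
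\item In $\dot z_j$, the levels $l<j$ contribute $O(\eta^d\Lambda_j)$ in the same way. The levels $l\geq j$ give each of $Z_j$ and $Z_{j+1}$ a velocity $O(\Lambda_kr_j)$, so they contribute $O(\eta\Lambda_k)$.
\item The coordinate $z_k$ enters the equations of the other coordinates only through the source $Z_{k+1}$. Those terms are $O(M_kD_k^{-d})=O(\nu\eta^d\Lambda_k)$.
\end{enumerate}
Item (c) compensates for the weight $\nu$ in $\|\cdot\|$. Since $\Lambda_j\leq q\Lambda_k$ for $j<k$, and since the equations are affine in $\tb_k$, the claim follows. By Lemma \ref{lem:apriori}, the reference chain solves \eqref{eq:skel} exactly, with $\beta_k^*$ in place of $\tb_k$.

\emph{The given chain.} By Lemma \ref{lem:apriori}, particles in distinct groups among $V_k$ and the blobs of levels $j\leq k$ interact through the same truncated kernels. By Lemma \ref{lem:var}, each center moves with the mean external velocity of its group. This departs from \eqref{eq:skel} in three ways.

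First, the blobs are not points of nominal mass. Replacing a blob by such a point changes the field it generates, and the gradient of that field, by at most a fraction $C_T\ep$ of the bounds used in (a) and (b). The same holds for replacing $m(V_k)$ by $M_k$. Replacing the mean of the field over a blob of level $j$ by the value at its center costs at most $C_T\ep\Lambda_jr_j$. Summing as in (a) and (b), and using (C3), we find an error of at most $C_T\ep\leq\kappa^2$ in the $\tau$-derivative of each coordinate.

Second, $Z_{k+1}$ moves with the mean of the field over $V_k$. By Taylor's formula, this differs from the value at $Z_{k+1}$ by
\[
O\Big(\vs(V_k)^2\sum_{j\leq k}m_jD_j^{-d-1}\Big)=O\big(\Lambda_k\eta^dr_{k+1}^2/D_k\big).
\]
The resulting error in $\nu z_k'$ is $O(\nu\eta^{d+2}\rho^2)=O(\kappa/\eta)$.

Third, $V_k$ generates the additional fields $G_j$. By \eqref{eq:G}, they add $O(\kappa/\eta)$ to $W'$. To $y'_\pm$ they add
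\[
\frac{G_k(X_{k,\pm1})-G_k(X_{k,0})}{\Lambda_kr_k}=H_\pm+O\Big(\frac\kappa\eta|\xi_k|\Big).
\]

\emph{Comparison.} By (C1), (C2), \eqref{eq:center} and $|\beta_n^{(i)}-\beta_n|\lesssim\kappa$, we have $\|W(0)-W^*(0)\|\lesssim\kappa$. Then \eqref{eq:LipV}, Gronwall's inequality and \eqref{eq:small} give
\[
\|W(\tau)-W^*(\tau)\|\leq\eta^{-1/10}\Big(\frac\kappa\eta+\sup_{[0,\tau]}|\zeta|\Big).
\]
Subtract the two equations for $y$ in the rotating frame, and use \eqref{eq:LipP} together with
\begin{gather*}
\cF(\xi_k^*+\zeta)-\cF(\xi_k^*)=\cF(\zeta)+O(|\xi_k^*||\zeta|),\\
\tb_kf^1(\bar y+\xi_k)-\beta_k^*f^1(\bar y+\xi_k^*)=(\tb_k-\beta_k^*)f^1(\bar y)+O(\kappa|\xi_k|+\eta^{7/4}|\zeta|).
\end{gather*}
Since $|\xi_k^*|\lesssim\eta^{5/3}$ and $d\geq2$, all the error terms are $O\big(\eta^{5/3}(\kappa/\eta+\sup_{[0,\tau]}|\zeta|)\big)$. This proves \eqref{eq:E} for large $T$.
\end{proof}

\subsection{Step 4: Transmission}
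We say that level $j$ \emph{fires with delay $s$} if
\begin{equation}\label{eq:fire}
|\xi_j(\tau)-\xi^u(\tau-T-s)|\leq T^{-1}e^{\gamma(\tau-T)}+\eta\qquad\text{for }0\leq\tau\leq T+S .
\end{equation}

\begin{lemma}\label{lem:trans}
We have $|H|\lesssim\kappa/\eta$ and $|\fa(R_{-\tau}H)|\lesssim\kappa$. If $k=n$, then $|H|\leq\kappa^2$. If $k<n$ and level $k+1$ fires with delay $s\in I_1\cup I_2$, then
\begin{equation}\label{eq:trans}
\int_0^{T+S}e^{-\gamma\tau}\fa(R_{-\tau}H)\,d\tau=\kappa\cR_0+e^{-\gamma T}\big(b_1\cR(s)+O(e^{-\gamma qS})+o(1)\big).
\end{equation}
\end{lemma}
\begin{proof}
The sum $H_++H_-$ is a second difference. So \eqref{eq:G} gives $|H|\lesssim\kappa/\eta$ and
\[
\fa(R_{-\tau}H)=\frac{r_k}{\Lambda_k}\,R_\tau\psi\cdot\nabla^2G_k(X_{k,0})[R_\tau\be,R_\tau\be]+O(\kappa\eta)=O(\kappa).
\]
If $k=n$, then $\vs(V_n)\lesssim\ep r_{n+1}$, and \eqref{eq:G} improves by a factor $\ep^2$.

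Now let $k<n$ and $\tau\leq q(T+S)$, so that $t\leq t_{k+1}$. We have $\nabla^2G_k(X_{k,0})=\sum_{x\in V_k}w_x\Xi(x)$, where $\Xi(x)$ is $\nabla^2K_{D_k/2}(X_{k,0}-x)$ minus its first-order Taylor polynomial at $x=X(V_k)$. The function $\Xi$ is globally Lipschitz and satisfies $|\Xi(x)|\lesssim D_k^{-d-3}|x-X(V_k)|^2$. We apply Lemma \ref{lem:apriori} at levels $k$ and $k+1$, and measure errors relative to $m_{k+1}r_{k+1}^2D_k^{-d-3}$.

The particles of $V_{k+1}$ contribute a relative amount $O(\nu/\eta^2)=O(\eta^2)$. The three blobs of level $k+1$ may be replaced by points of mass $m_{k+1}$ with relative error $O(\eta)$. These points lie within $O(r_{k+1})$ of $X(V_k)$, and their unweighted mean lies within $O(\eta r_{k+1})$ of it. Finally, $X_{k,0}-X(V_k)=-D_k(\be+O(\eta))$. Expanding $\Xi$ to second order at the three points and using \eqref{eq:scales}, we obtain
\[
\fa(R_{-\tau}H)=\kappa\big(\cT_\tau(Q(y_{k+1}))+O(\eta)\big)\qquad\text{for }\tau\leq q(T+S).
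\]

Level $k+1$ runs on the clock $\sigma=\tau/q$. By \eqref{eq:fire}, on this interval
\[
Q(y_{k+1})=R_\sigma\big[Q(\bar y)+\Delta(\sigma-T-s)\big]R_\sigma^\top+O\big(T^{-1}e^{\gamma(\sigma-T)}+\eta\big).
\]
Because $q<1$ and $\eta=o(e^{-\gamma qT})$, the error terms contribute $o(\kappa e^{-\gamma qT})$ to the integral in \eqref{eq:trans}.

For $\tau>q(T+S)$ we have no description of level $k+1$. However, the true integrand and the main term are both $O(\kappa e^{-\gamma\tau})$, with a constant independent of $S$. We may thus integrate the main term over all $\tau>0$, at a cost of $O(\kappa e^{-\gamma q(T+S)})$. Since $\Omega T,\Omega qT\in2\pi\Z$, the result is
\[
\kappa\cR_0+\kappa e^{-\gamma qT}\,q\int_{-T}^\infty e^{-\gamma q\sigma}\,\cT_{q\sigma}\big(R_\sigma\Delta(\sigma-s)R_\sigma^\top\big)\,d\sigma=\kappa\cR_0+\kappa e^{-\gamma qT}\big(\cR(s)+o(1)\big).
\]
It remains to recall that $\kappa e^{-\gamma qT}=b_1e^{-\gamma T}$.
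\end{proof}

\subsection{Step 5: Conclusion}
We show, by downward induction on $k$, that every level of a chain of type $i$ fires with a delay in $I_i$. By Lemmas \ref{lem:red} and \ref{lem:trans}, the function $\zeta$ satisfies the bounds of Lemma \ref{lem:amp} with $h=(\tb_k-\beta_k^*)f^1(\bar y)+R_{-\tau}H$. The quantity in \eqref{eq:A} is
\[
\mathcal A=\cp(\beta_k-\beta_k^*)+\cm(\tb_k-\beta_k^*)+\int_0^{T+S}e^{-\gamma\tau}\fa(R_{-\tau}H)\,d\tau+o(e^{-\gamma T}).
\]
If $k=n$, then \eqref{eq:betai} gives $e^{\gamma T}\mathcal A=e^{-\gamma s_i}+o(1)$. If $k<n$ and level $k+1$ fires with delay $s\in I_i$, then \eqref{eq:beta} and \eqref{eq:trans} give
\[
e^{\gamma T}\mathcal A=e^{-\gamma F(s)}+O(e^{-\gamma qS})+o(1).
\]
Take $S$ large and then $T$ large. By \eqref{eq:trap}, in both cases $\mathcal A=e^{-\gamma(T+s')}$ with $s'\in I_i$. Lemma \ref{lem:amp} and the bound $|\xi_k^*|\lesssim\eta^{5/3}$ show that level $k$ fires with delay $s'$. This completes the induction.

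Finally we read off the delay of level $1$. Let $\Psi(y)$ be the sum of $\min(|x\cdot e_2|,1)$ over the three vectors $x=y_+,\ y_-,\ y_+-y_-$. The deeper levels carry a fraction $O(\nu)$ of the mass. So Lemma \ref{lem:apriori} gives $\cO(t)=2m_1^2(\Psi(y_1)+o(1))$. At the time defined by $\Lambda_1t=T+\sigma$, with $\sigma\leq0$ bounded, \eqref{eq:fire} yields
\[
\cO(t)=2m_1^2\big(\Psi_\sigma(s)+o(1)\big)\ \text{ for some }s\in I_i,\qquad\Psi_\sigma(s)\coloneqq\Psi\big(R_\sigma(\bar y+\xi^u(\sigma-s))\big).
\]
If $\Omega\sigma\in2\pi\Z$ and $\sigma\to-\infty$, then \eqref{eq:unst} gives $\Psi_\sigma(s)=2|\phi\cdot e_2|e^{\gamma(\sigma-s)}+O(e^{2\gamma\sigma})$. As $I_1$ lies to the left of $I_2$, there is a bounded open interval $\Sigma\subset(-\infty,0)$, independent of $T$, such that
\[
\inf_{\sigma\in\Sigma,\ s\in I_1}\Psi_\sigma(s)>\sup_{\sigma\in\Sigma,\ s\in I_2}\Psi_\sigma(s).
\]
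For large $T$, Proposition \ref{prop:key} follows with $\mathcal W=(T+\Sigma)/\Lambda_1$. \qed

\section{Proof of Main Results}\label{sec:MR}
Fix $d<p<\infty$. Fix parameters as in Proposition \ref{prop:key}, with $T$ so large that $\rho^d<q^p$. Let $\varrho$ be a smooth probability density supported in the unit ball, and define
\begin{equation}\label{eq:ombar}
\bar\om(x)=\sum_{j\geq1}\ \sum_{\iota\in\{-1,0,1\}}\frac{m_j(1+\iota\beta_j)}{(\ep r_j)^d}\,\varrho\Big(\frac{x-P_{j,\iota}}{\ep r_j}\Big).
\end{equation}
The bumps have disjoint supports contained in the unit ball. The function $\bar\om$ has mass $M_0$ and is smooth away from the origin. It lies in $L^p$, because $\|\bar\om\|_{L^p}^p\leq C_\ep\sum_jq^{-jp}\rho^{jd}<\infty$.

\begin{lemma}\label{lem:prob}
There is $c>0$ such that the following holds for all large $N'$ and for $i=1,2$. Take $N'$ independent points with density $\bar\om/M_0$, and give each the weight $w$, where $|N'w/M_0-1|\leq\ep/4$. With probability at least $c$, they satisfy conditions (C1) and (C2) for a chain of type $i$ of some depth.
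\end{lemma}
\begin{proof}
Fix a large constant $\bar N$, and define the depth $n$ by $\bar N\leq N'\nu^n<\bar N/\nu$. Consider the following event $\mathcal B$. Each of the four bumps indexed by $(n,\iota)$ and $(n+1,0)$ receives exactly $\lfloor N'm/M_0\rfloor$ points, where $m$ is its nominal mass in a chain of type $i$ and depth $n$. No other bump of level greater than $n$ receives a point.

The expected total number of points on the levels $j\geq n$ is $N'\nu^{n-1}\leq\bar N/\nu^2$, and the four prescribed numbers add up to no more than this. The expected number in each of the four bumps is at least $\bar N/4$. By the multinomial formula, $\PP(\mathcal B)\geq2c$ for large $N'$, with $c>0$ depending only on $\bar N$ and $\nu$. On $\mathcal B$, the four blobs satisfy (C2) if $\bar N$ is large.

Conditionally on $\mathcal B$, the remaining $N'(1-\nu^{n-1})+O(1)$ points are independent on the levels $j<n$. The number in a bump of nominal mass $m$ is binomial with mean $(1+O(1/N'))N'm/M_0$. By Chebyshev's inequality, the conditional probability that one of these numbers deviates from its mean by more than a fraction $\ep/4$ is at most
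\[
\frac C{\ep^2}\sum_{j<n}\frac1{N'\nu^j}\leq\frac C{\ep^2\bar N}\leq\frac12 .
\]
Outside this event, (C2) holds for all blobs. Condition (C1) is automatic.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Equation \eqref{eq:wsys} is invariant under $x(t)\mapsto\ell x(\lambda t)+z$, $w\mapsto\lambda\ell^dw$, and this transformation multiplies strains by $\lambda$. Let $(\lambda_l)_{l\geq1}$ be dense in $(0,\infty)$. Put $z_0=0$, and choose $z_l$ inductively so large that
\begin{equation}\label{eq:z}
z_l\geq2z_{l-1},\qquad|\be|z_{l-1}+1\leq\vartheta_0z_l,\qquad z_l^{-d}t_1/\lambda_l\leq\vartheta_0,\qquad Cz_l^{-d}\leq\ep\lambda_l,
\end{equation}
where $C$ is the constant in Lemma \ref{lem:sep}(i). Define
\[
\om^0=a\varrho+\sum_{l\geq1}\om^{(l)},\qquad\om^{(l)}(x)=\lambda_l\,\bar\om\Big(\frac{x-z_l\be}{\ell_l}\Big).
\]
We take $\ell_l\in(0,1]$ so small that the sum over $l$ has mass less than one, lies in $L^p$, and has finite moments of all orders. The constant $a>0$ makes the total mass one.

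We call the particles that start in $\operatorname{supp}\om^{(l)}$ the $l$-th \emph{copy}. Fix $l$. Apply Lemma \ref{lem:sep} to the whole system, with $M=1$, $L=0$, $D=z_l$ and $t_*=t_1/\lambda_l$. The groups are the nonempty copies $l'\geq l$ and, near the origin, the group of all other particles. By \eqref{eq:z}, the following hold up to time $t_1/\lambda_l$ for every sample. The $l$-th copy has strain at most $\ep\lambda_l$, so after rescaling it satisfies (C3). It lies in the slab $|\mathsf h(x)-z_l|\leq z_l/4$, and every other particle has $|\mathsf h(x)-z_l|\geq3z_l/4$.

Let $\chi_l$ be a bounded Lipschitz function of the height, equal to $1$ on the slab and to $0$ where $|\mathsf h-z_l|\geq z_l/2$. The functional
\[
\cO_l(\mu)=(\lambda_l\ell_l^d)^{-2}\iint\chi_l(x)\chi_l(x')\,\varphi\Big(\frac{x-x'}{\ell_l}\Big)\,d\mu(x)\,d\mu(x')
\]
is Lipschitz on $\mathcal P(\R^d)$ with respect to $\dBL$. For $t\leq t_1/\lambda_l$, the number $\cO_l(\om_N(t))$ equals the observable $\cO(\lambda_lt)$ of the rescaled copy.

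Let $\mathcal B_l^i$ be the event that the rescaled initial positions and weights of the $l$-th copy satisfy (C1) and (C2) for a chain of type $i$. By Proposition \ref{prop:key}, whenever $\lambda_lt\in\mathcal W$,
\begin{equation}\label{eq:gap}
\cO_l(\om_N(t))\geq\theta_1\ \text{ on }\mathcal B_l^1,\qquad\cO_l(\om_N(t))\leq\theta_2\ \text{ on }\mathcal B_l^2 .
\end{equation}

Now fix $t>0$ and an integer $k$. By density, there is a set $\mathcal K$ of $k$ indices $l$ with $\lambda_lt\in\mathcal W$. Choose $r>0$ so small that, for each $l\in\mathcal K$, the oscillation of $\cO_l$ on any ball of radius $r$ is less than $\theta_1-\theta_2$. Given $\mu\in\mathcal P(\R^d)$, \eqref{eq:gap} provides indices $i_l\in\{1,2\}$ such that
\[
\{\dBL(\om_N(t),\mu)\leq r\}\cap\mathcal B_l^{i_l}=\emptyset\qquad\text{for all }l\in\mathcal K .
\]
Condition on the copy to which each particle belongs. The initial positions in different copies are then independent, and those within one copy are independent samples from the normalized density $\om^{(l)}$. By the law of large numbers, with probability tending to one, the hypothesis of Lemma \ref{lem:prob} holds for all $l\in\mathcal K$, with $w=(N\lambda_l\ell_l^d)^{-1}$. In that case the events $\mathcal B_l^{i_l}$ are conditionally independent, and each has conditional probability at least $c$. Therefore
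\[
\limsup_{N\to\infty}\ \sup_{\mu}\PP\big(\dBL(\om_N(t),\mu)\leq r\big)\leq(1-c)^k .
\]
Since $k$ is arbitrary, \eqref{eq:main} follows. \qed

\subsection{Proof of Corollary \ref{cor:main}}
Suppose the two-particle law converged to $\mu\otimes\mu$ along a subsequence. By exchangeability, $\int\varphi\,d\om_N(t)\to\int\varphi\,d\mu$ in mean square along it, for every bounded continuous $\varphi$. Then $\om_N(t)\to\mu$ in probability, which contradicts \eqref{eq:main}. This proves (i).

For (ii), conservation of $\sum_i|x_i|^2$ and the strong law of large numbers show that the sequence $(\om_N(t))_N$ is almost surely tight. So any weak-* limit is a limit in $\dBL$. The existence and the value of a limit are invariant under finite permutations of $(x_i^0)$. By the Hewitt--Savage law, either there is almost surely no limit, or there is almost surely a deterministic one. The second alternative contradicts \eqref{eq:main}.

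It remains to bound the initial modulated energy. Write
\[
\mathfrak F_N(0)=\frac{N-1}N\,Y_N-2Y_N'+\mathsf E,\qquad\mathsf E=\int(\g\ast\om^0)\,\om^0\,dx,
\]
where $Y_N$ is the average of $\g(x_i^0-x_j^0)$ over $i\neq j$, and $Y_N'$ is the average of $(\g\ast\om^0)(x_i^0)$. Both are U-statistics with mean $\mathsf E$. Since $p>d$ and $\om^0$ has finite moments, H\"older's inequality shows that their kernels lie in $L^{1+1/d}(\PP)$.

By Hoeffding's representation \cite{Hoeffding}, $Y_N$ is an average of means of $\lfloor N/2\rfloor$ independent terms. The von Bahr--Esseen inequality \cite{BE} then gives $\|Y_N-\mathsf E\|_{L^{1+1/d}(\PP)}=O(N^{-1/(d+1)})$. Since $(Y_N)$ is a reversed martingale, Doob's inequality gives the same bound for $\sup_{N'\geq N}|Y_{N'}-\mathsf E|$. The Borel--Cantelli lemma along powers of two yields $|Y_N-\mathsf E|=O(N^{-1/(d+2)})$ almost surely. The same argument applies to $Y_N'$, and (ii) follows. \qed

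\end{document}
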